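# Pfister's theorem and the Positivstellensatz with few squares of singly exponential degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound simultaneously the number of squares and their degrees in Hilbert's 17th problem. A nonnegative polynomial of degree $d$ in $k$ variables is a sum of $2^k$ squares of rational functions of degree at most $(2^kd)^{O(k^2)}$. The previous estimate, due to Lombardi, Perrucci and Roy, is a tower of five exponentials and does not keep the number of squares within Pfister's bound. We also show that any representation can be shortened to $2^k$ squares while multiplying its degree by a factor depending only on $k$. Finally, we obtain Positivstellensatz certificates of singly exponential degree in which the number of squares is independent of the degree of the input.

## 1. Introduction

The letter $\mathbf R$ denotes a real closed field, and $x=(x_1,\dots,x_k)$ with $k\ge1$. The constant $C$ and the constants implied by $O(\cdot)$ are absolute.

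### 1.1 Hilbert's 17th problem

Artin [Ar] proved that a nonnegative polynomial is a sum of squares of rational functions. Pfister [Pf] bounded the length of the sum.

**Theorem 1.1.1 (Pfister).** *If $P\in\mathbf R[x]$ is nonnegative on $\mathbf R^k$, then $P$ is a sum of $2^k$ squares in $\mathbf R(x)$.*

### 1.2 Positivstellensatz

Consider a system of sign conditions
$$h\ne0,\qquad g_1\ge0,\ \dots,\ g_m\ge0,\qquad f_1=0,\ \dots,\ f_s=0. \tag{1}$$
Several conditions $\neq0$ can be merged by taking their product. Write $g_J=\prod_{j\in J}g_j$. An *incompatibility* of (1) is an identity
$$h^{2e}+\sum_{J\subset\{1,\dots,m\}}\sigma_Jg_J+\sum_iW_if_i=0, \tag{2}$$
where the $W_i$ are polynomials and the $\sigma_J$ are sums of squares of polynomials. Its *degree* is the largest degree of its terms. By the Positivstellensatz [Kr, St], an incompatibility exists exactly when (1) has no solution in $\mathbf R^k$. Stengle deduced that the denominator in Artin's theorem can be chosen to vanish only at zeros of $P$.

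### 1.3 Historical background on degrees and numbers of squares

Lombardi, Perrucci and Roy [LPR] bounded the degrees in Stengle's form of Artin's theorem by
$$2^{2^{2^{d^{4^k}}}},$$
and the degree of (2) by a tower of the same height. Recent work still quotes this as the best general estimate [ADHS]. Sharp bounds are known on curves [BSV]. The known lower bounds are linear in $k$ for Hilbert's problem [BGP] and exponential in $k$ for the Positivstellensatz [GV].

The number of squares has been studied separately. See [Be] for refinements of Pfister's theorem, and Mahé [Ma] for analogues over rings. These results come without degree estimates. Since Theorem 1.1.1 holds over every real closed field, some degree bound in terms of $k$ and $d$ must exist, but we know of no explicit one in the literature.

### 1.4 Our results

**Theorem 1.4.1 (Pfister's theorem with singly exponential degree estimates).** *Let $P\in\mathbf R[x]$ be nonnegative, of degree $d\ge2$. Then*
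$$P=\sum_{i=1}^{2^k}\frac{P_i^2}{Q^2},\qquad \deg P_i,\ \deg Q\le(2^kd)^{Ck^2}.$$

The next theorem shows that any degree bound for Artin's theorem, present or future, carries over to Pfister's theorem.

**Theorem 1.4.2 (Shortening at linear cost).** *Let $e\geq 1$. Suppose that $P\sum_jt_j^2=\sum_js_j^2$, where the $s_j,t_j\in\mathbf R[x]$ have degree at most $e$ and some $t_j$ is nonzero. Then $P=\sum_{i=1}^{2^k}P_i^2/Q^2$ with*
$$\deg P_i,\ \deg Q\le252\,k^2\,18^k\,e.$$

Stengle's condition on the denominator, which is part of the statement in [LPR], costs a factor quadratic in $k$ in the number of squares.

**Theorem 1.4.3 (Improved Hilbert's 17th problem with few squares).** *In Theorem 1.4.1, if $4(k+1)^22^k$ squares are allowed, then $Q$ can be chosen so that its zeros in $\mathbf R^k$ are zeros of $P$.*

**Theorem 1.4.4 (Positivstellensatz with few squares).** *Suppose that the polynomials in (1) have degree at most $d$, where $d\ge2$, and that (1) has no solution in $\mathbf R^k$. Put $n=k+m+1$. Then (1) has an incompatibility of degree at most $d^{Cn^4}$ in which each $\sigma_J$ is a sum of at most $5(n+1)^22^n$ squares.*

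For $m=0$ this is a Real Nullstellensatz of degree $d^{O(k^4)}$ with $O(k^22^k)$ squares, whatever the number of equations.

We do not determine the optimal degree in Theorem 1.4.1. In particular, we have not decided whether it is polynomial in $k$ and $d$. In Theorem 1.4.4 the number of inequalities enters the exponent. Also, we work over a real closed field, whereas [LPR] allows weighted squares over any ordered field.

Here is the strategy. For a linear functional $\ell$, consider the quadratic forms $\ell(v^2)$ and $\ell(Pv^2)$ on polynomials $v$ of degree at most $D$. We show that their signatures are close when $P\geq0$ and $D$ is singly exponential. A minimization argument turns this into a short sum of squares. The ingredients are:

- second-order conditions for a quadratic map, as used by Agrachev [Ag] and by Burer and Monteiro [BM];
- Pfister's multiplicative forms and the Tsen–Lang dimension count [Pf];
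- Forster's bound on sign rank [Fo], which limits the number of cases in a case by case reasoning;
- Hermite's quadratic forms, Thom encodings and mixed Taylor formulas, which are also central in [LPR];
- the Euler–Jacobi formula, applied along a chain of Jacobians like the one in Khovanskii's Rolle argument [Kh];
- an explicit form of the argument, going back to Quillen and Ojanguren [Oj], that moves the poles of an isometry.

Linear functionals of this kind are the main tool in [BGP, BSV]. A relation among squares and the growth of a Hilbert function are also the starting point of Beraldo's recent work on Lang's conjecture [Ber].

### 1.5 Organization of the paper

Section 2 relates signatures to short sums of squares. Section 3 develops a calculus of approximate signatures. Section 4 expresses Hermite's theory in this calculus, and Section 5 uses it to eliminate the variables. Section 6 moves the denominators and needs only Section 2. The main theorems are proved in Section 7.

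Once the numerical parameters are fixed, each main theorem is a first-order statement. By Tarski's principle we may therefore assume that $\mathbf R=\mathbb R$.

## 2. Shortening a sum of squares

In this section $P\in\mathbb R[x]$ has degree $d\ge2$. The results used later are Proposition 2.1.2, Lemma 2.2.1 and Theorem 2.2.2.

### 2.1 Balanced polynomials

Let $V_D$ be the space of polynomials of degree at most $D$. Its dimension $N_D=\prod_{i=1}^k\frac{D+i}{i}$ satisfies
$$N_{D+e}\le(1+e/D)^kN_D,\qquad N_{2D+e}\le2^k(1+e/2D)^kN_D. \tag{3}$$
For a linear functional $\ell$ on $\mathbb R[x]$ and a symmetric $r\times r$ polynomial matrix $H$, let $\ell_D[H]$ be the quadratic form $v\mapsto\ell(v^{\mathrm t}Hv)$ on $V_D^r$. We write $n_+$ and $n_-$ for the positive and negative indices of a form, and $|s|^2=\sum s_i^2$.

For every $q$ there are real symmetric matrices $\gamma_1,\dots,\gamma_q$ with $\gamma_i^2=I$ and $\gamma_i\gamma_j=-\gamma_j\gamma_i$ for $i\ne j$. We call them *Clifford matrices*.

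**Definition 2.1.1.** The polynomial $P$ is *$D$-balanced* if, for every $\ell$,
$$n_+(\ell_D[1])+n_-(\ell_D[P])\le\tfrac54N_D .$$

**Proposition 2.1.2.** *Under the hypothesis of Theorem 1.4.2, $P$ is $9ke$-balanced.*

*Proof.* Put $D=9ke$, $\sigma=\sum s_j^2\neq0$ and $\Delta=N_{D+e}-N_D$. By (3), $\Delta\le N_D/8$. Take Clifford matrices, of size $m$ say, and let $\Gamma_0=\sum t_j\gamma_j$ and $\Gamma_1=\sum s_j\gamma_j$. Then
$$P\,\Gamma_0^{\mathrm t}\Gamma_0=\Gamma_1^{\mathrm t}\Gamma_1=\sigma I_m .$$
Each $\Gamma_i$ embeds $V_D^m$ in $V_{D+e}^m$ with codimension $m\Delta$. Hence
$$n_+(\ell_D[\sigma])\ge n_+(\ell_{D+e}[1])-\Delta\ge n_+(\ell_D[1])-\Delta,$$
and likewise $n_-(\ell_D[\sigma])\ge n_-(\ell_D[P])-\Delta$. The two indices of $\ell_D[\sigma]$ add up to at most $N_D$. ∎

**Proposition 2.1.3.** *Let $D\ge2kd$ and $p=2^{k+1}$. If $P$ is $D$-balanced, then $|s|^2=P|t|^2$ for some $s,t\in V_D^p$ with $t\ne0$.*

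*Proof.* Consider the quadratic map $\Phi(s,t)=|s|^2-P|t|^2$ from $V_D^{2p}$ to $V_{2D+d}$, and choose Euclidean norms on both spaces. Let $z$ minimize $\|\Phi\|^2$ on the unit sphere. Suppose that the minimum $\mu$ is positive, and put $\ell=\langle\Phi(z),\cdot\rangle$.

Let $w$ be orthogonal to $z$ and satisfy $\Phi(z,w)=0$, where $\Phi(\cdot,\cdot)$ is the polar form. For all real $\tau$,
$$\|\Phi(z)+\tau^2\Phi(w)\|^2=\|\Phi(z+\tau w)\|^2\ge\mu\,(1+\tau^2\|w\|^2)^2 .$$
Comparing the terms in $\tau^2$ gives $\ell(\Phi(w))\ge\mu\|w\|^2$. Thus $\ell\circ\Phi$ is positive definite on a subspace of codimension at most $N_{2D+d}+1$.

Since $P$ is balanced, $n_+(\ell\circ\Phi)\le\frac54pN_D$. It follows that
$$N_{2D+d}+1\ge\tfrac34pN_D=\tfrac32\,2^kN_D .$$
But (3) gives $N_{2D+d}\le\exp(1/4)\,2^kN_D$, and $2^kN_D\ge10$. This is a contradiction, so $\Phi(z)=0$. If $t$ were zero, $s$ would be zero too. ∎

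### 2.2 Reaching Pfister's number

A star denotes the conjugate transpose, with conjugation acting on coefficients.

**Lemma 2.2.1 (Pfister's matrices).** *Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, and let $a\in\mathbb K[x]^{2^j}$ be nonzero, of degree at most $D$. There are a matrix $M$ of size $2^j$ over $\mathbb K[x]$ and a nonzero $m\in\mathbb R[x]$ with*
$$M^*M=m^2(a^*a)I,\qquad\deg M\le3^jD,\qquad\deg m\le(3^j-1)D.$$

*Proof.* For $j=0$ take $M=(a)$ and $m=1$. For $j\ge1$, split $a$ into halves $a_1,a_2$. If one half vanishes, use two diagonal copies of the matrix of the other half. Otherwise let $M_i,m_i$ be given by induction, put $c_i=a_i^*a_i$, and take
$$M=\begin{pmatrix}m_2^2c_2M_1&m_1m_2c_2M_2^*\\ m_1m_2c_2M_2&-M_2M_1^*M_2^*\end{pmatrix},\qquad m=m_1m_2^2c_2 .$$
The identity follows from $M_i^*M_i=M_iM_i^*=m_i^2c_iI$, and the degree bounds are immediate. ∎

**Theorem 2.2.2 (From signatures to $2^k$ squares).** *Let $D\ge2kd$. If $P$ is $D$-balanced, then $P=\sum_{i=1}^{2^k}P_i^2/Q^2$ with degrees at most $28k\,18^kD$.*

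*Proof.* Group the entries of the vectors of Proposition 2.1.3 in pairs. This gives nonzero $a,b\in\mathbb C[x]^{2^k}$ with $a^*a=P\,b^*b$. With the notation of Lemma 2.2.1, the matrices $X=m_bM_a$ and $Y=m_aM_b$ are nonsingular, have degree at most $E=2\cdot3^kD$, and satisfy $X^*X=P\,Y^*Y$.

Let $\psi(s,t)=\sum s_i^2-P\sum t_i^2$, a quadratic form in $2^{k+1}$ variables. For every $v\in\mathbb C[x]^{2^k}$, the vector $z=(Xv,Yv)$ satisfies
$$\psi(\operatorname{Re}z)+\psi(\operatorname{Im}z)=v^*(X^*X-PY^*Y)v=0. \tag{4}$$
We solve $\psi(z)=i\,w^2$ with $v$ and $w\in\mathbb C[x]$ of degree at most $T=3k2^kE$. This is a system of at most $N_{2T+3E}$ homogeneous equations in $(2^k+1)N_T$ complex unknowns. By (3),
$$N_{2T+3E}\le2^k\exp(2^{-k-1})N_T<(2^k+1)N_T .$$
So there is a nonzero solution, and necessarily $v\ne0$.

If $w\ne0$, replace $v$ by $\bar wv$. In either case the real part of $\psi(z)$ now vanishes, that is, $\psi(\operatorname{Re}z)=\psi(\operatorname{Im}z)$. By (4), both values are zero. We obtain $|s|^2=P|t|^2$ with $s,t\in\mathbb R[x]^{2^k}$ and $t\neq0$, of degree at most $E+2T\le14k6^kD$.

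Finally, let $M,m$ be given by Lemma 2.2.1 for $t$. Then $|Ms|^2=P\,(m|t|^2)^2$, and the degrees have been multiplied by at most $2\cdot3^k$. ∎

## 3. Approximate signatures

In Sections 3 to 5, $P\in\mathbb R[x]$ is nonnegative of degree $d\ge2$. We first set up a calculus in which congruent matrices have almost the same signature. We then show that it supports case by case reasoning and positivity arguments.

### 3.1 Basic rules

Let $\mathbf F_0$ be the field generated by the coefficients of $P$. Order $\mathbb R(\delta_1,\dots,\delta_k)$ so that each $\delta_j$ is positive and infinitesimal over $\mathbb R(\delta_1,\dots,\delta_{j-1})$, and let $\mathbf L$ be its real closure. Put
$$\mathbf F_j=\mathbf F_0(\delta_1,\dots,\delta_j),\qquad\mathbf F=\mathbf F_k,\qquad B=\mathbf F[x],\qquad K=\mathbf F(x).$$
Fix $D\geq1$ and a functional $\ell$ that is *generic*: its values on monomials are real and algebraically independent over $\mathbf F_0$. Extend $\ell$ linearly to $\mathbf L[x]$. No constant below depends on $D$ or $\ell$.

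A *form* is a symmetric matrix over $B$ with nonzero determinant. For a form $H$, the quadratic form $\ell_D[H]$ is nondegenerate. Indeed, its determinant is a polynomial over $\mathbf F$ in the values of $\ell$, and this polynomial does not vanish at the sum of the evaluations at $N_D$ general points. Define
$$\operatorname{sg}(H)=\frac{\text{signature of }\ell_D[H]}{N_D}.$$
Its absolute value is at most the size of $H$.

A *virtual form* is a formal real linear combination of forms. We identify orthogonal sums with sums, and the matrix $-H$ with the opposite of $H$. Both $\operatorname{sg}$ and $\otimes$ extend to virtual forms. The $1\times1$ form with entry $g$ is written $\langle g\rangle$.

**Definition 3.1.1.** We write $\varphi\equiv_c\varphi'$ if
$$|\operatorname{sg}(\langle g\rangle\otimes(\varphi-\varphi'))|\le c/D\quad\text{for every nonzero }g\in B .$$

Constants add when such relations are added. Tensoring with $\sum\lambda_i\langle g_i\rangle$ multiplies the constant by at most $\sum|\lambda_i|$.

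**Lemma 3.1.2.** *Let $H$ be a form of size $r$.*

1. *If $H'=U^{\mathrm t}HU$ is a form, where $U$ is a square matrix over $\mathbf L[x]$ of degree at most $e$, then $H'\equiv_{4kre}H$.*
2. *There is such a $U$ over $B$, of degree at most $r\deg H$, for which $H'$ is diagonal.*
3. *If $H$ and a symmetric matrix $H_1$ are defined over $\mathbf F_{j-1}[x]$, then the matrix $H+\delta_jH_1$ is $\equiv_0H$.*

*Proof.* (1) Both $\ell_D[gH]$ and $\ell_D[gH']$ are restrictions of $\ell_{D+e}[gH]$ to subspaces of codimension $r(N_{D+e}-N_D)$. Such a restriction changes the signature by at most the codimension. If $ke\le D$, apply (3). Otherwise the trivial bound $2r$ suffices.

(2) After a general rational change of basis, the leading principal minors of $H$ are nonzero. Apply Jacobi's diagonalization, whose matrix consists of minors of $H$.

(3) Multiply $g$ by a nonzero constant so that it differs from a nonzero $g_0\in\mathbf F_{j-1}[x]$ by coefficients infinitesimal over $\mathbb R(\delta_1,\dots,\delta_{j-1})$. The two quadratic forms to be compared are then infinitesimal perturbations of the nondegenerate form $\ell_D[g_0H]$. ∎

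### 3.2 Case by case reasoning

By an *algebra* we mean a commutative $B$-algebra $A$, with a fixed finite basis containing $1$, such that $A\otimes K$ is étale over $K$. Let $r$ be its rank. An element $a\in A$ is *regular* if it is invertible in $A\otimes K$. Its *height* is the degree of its multiplication matrix. For regular $a$, let $\langle a\rangle_A$ be the Gram matrix of $(u,u')\mapsto\operatorname{Tr}(auu')$.

Fix a list $a_1,\dots,a_p$ of regular elements of height at most $e$, with repetitions allowed. Write $a_I=\prod_{i\in I}a_i$ and $\epsilon_I=\prod_{i\in I}\epsilon_i$.

**Definition 3.2.1.** A vector $\epsilon\in\{\pm1\}^i$, with $0\le i\le p$, is *consistent* if some $\mathbf F$-linear functional $\lambda:A\to\mathbf F$ satisfies $\epsilon_I\lambda(a_I)>0$ for all $I\subset\{1,\dots,i\}$. Let $\mathcal S$ be the set of consistent vectors of length $p$.

Initial segments of consistent vectors are consistent, and a consistent vector gives equal signs to equal elements. An inconsistent vector is *minimal* if its proper initial segments are consistent. The *face* of $\epsilon$ is the set of vectors of length $p$ that begin with $\epsilon$.

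For a real function $f=\sum_I\hat f(I)\epsilon_I$ on $\{\pm1\}^p$ and a regular element $b$, put
$$\|f\|=\sum_I|\hat f(I)|,\qquad[f]_b=\sum_I\hat f(I)\langle ba_I\rangle_A .$$
We omit $b$ when it is $1$. The indicator function of a face has norm $1$, and restriction to a face does not increase norms.

**Proposition 3.2.2 (Case by case reasoning).** *Put $W=r^4N_{pe}^2$.*

1. *There are at most $W$ consistent vectors of each length.*
2. *Suppose that the restriction of $f$ to the face of every minimal inconsistent vector has norm at most $L$. Then $[f]_b\equiv_c[f\mathbf 1_{\mathcal S}]_b$ with $c=8krp^2eLW$.*

*Proof.* (1) We use Forster's theorem [Fo]: if $Z$ is a $w\times n$ matrix with entries $\pm1$, then every real matrix with the same signs has rank at least $\sqrt{wn}/\|Z\|_{\rm op}$. By Tarski's principle, this holds for matrices over any ordered field.

Suppose that there are $w$ consistent vectors of length $i$, with functionals $\lambda_\epsilon$. The matrix $(\lambda_\epsilon(a_I))_{\epsilon,I}$ has rank at most $r^2N_{pe}$, since this bounds the dimension of the span of the $a_I$. Its sign matrix $(\epsilon_I)$ has $2^i$ columns and orthogonal rows, so its operator norm is $2^{i/2}$. Hence $\sqrt w\le r^2N_{pe}$.

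(2) Let $\epsilon$ be inconsistent of length $i$, and let $b'$ be regular. We claim that
$$2^{-i}\sum_{I\subset\{1,\dots,i\}}\epsilon_I\langle b'a_I\rangle_A\equiv_{4krpe}0. \tag{5}$$
By Gordan's alternative, $\sum c_I\epsilon_Ia_I=0$ for some $c_I\ge0$ in $\mathbf F$, with one coefficient $c_{I_0}$ equal to $1$. Put $A'=A[z_1,\dots,z_i]/(z_j^2-\epsilon_ja_j)$. The sum in (5), without the factor $2^{-i}$, is the Gram matrix $H$ of $2^{-i}\operatorname{Tr}_{A'/B}(b'uu')$.

Let $Z_I$ be the multiplication matrix of $z_I$. These matrices have degree at most $pe$, commute, and are self-adjoint for $H$. Take Clifford matrices $\gamma_I$, of size $m$ say, and put
$$\Gamma=\sum_{I\ne I_0}\sqrt{c_I}\,\gamma_I\otimes Z_I .$$
The cross terms cancel, so
$$\Gamma^{\mathrm t}(I_m\otimes H)\Gamma=-I_m\otimes Z_{I_0}^{\mathrm t}HZ_{I_0}.$$
Apply Lemma 3.1.2(1) to both sides and divide by $2m2^i$. This proves (5).

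By (1), the complement of $\mathcal S$ is a disjoint union of at most $2pW$ faces of minimal inconsistent vectors. On each such face, expand $f$ in the remaining coordinates. Then apply (5) with $b'=ba_J$, for each set $J$ of remaining coordinates. ∎

### 3.3 Positivity

The functional $\operatorname{sg}$ need not be positive on tensor squares. The next theorem replaces this missing property. Put $q_0=\langle1\rangle-\langle P\rangle$. All random variables take finitely many values, and $\mathbb E$ denotes expectation.

**Theorem 3.3.1 (Positivity of tensor squares).** *Let $\phi$ be a random diagonal form of size at most $n$, with entries of degree at most $e$, where $e\ge d$. If*
$$2q_0+k\,\mathbb E(\phi\otimes\phi)\equiv_c0,$$
*then $|\operatorname{sg}(q_0)|\le\frac14+(c+1)(kne)^{O(k)}/D$.*

*Proof.* Take independent copies $\phi_1,\dots,\phi_t$ of $\phi$. In the algebra $A=B$, make a list that starts with $P$ and continues with $t$ blocks. The $i$-th block consists of $P$ and two copies of the list of entries of $\phi_i$. The total length is at most $p=1+t(2n+1)$. Put $W=N_{pe}^2$.

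Let $\epsilon_0$ be the sign of the initial $P$. In the $i$-th block, call the signs $\eta$, $(\epsilon_a)$ and $(\epsilon'_a)$, and put
$$\xi_i=2(1-\eta)+k\Big(\sum_a\epsilon_a\Big)\Big(\sum_a\epsilon'_a\Big).$$
Then $[\xi_i]=2q_0+k\,\phi_i\otimes\phi_i$ and $\|\xi_i\|\le M:=4+kn^2$. On consistent vectors with $\epsilon_0=-1$ we have $4\le\xi_i\le M$.

Let $\mathcal S_i$ be the set of consistent vectors for the list up to the end of block $i$. Both values of $\epsilon_0$ are consistent. Define
$$f_0=1-\epsilon_0,\qquad f_i=f_{i-1}\,(1-\xi_i/M)\,\mathbf 1_{\mathcal S_i}.$$
The function $f_i$ has at most $W$ nonzero values, and they lie between $0$ and $2\exp(-4i/M)$. Therefore
$$\|f_i\|\le2W\exp(-4i/M). \tag{6}$$

On the face of a minimal inconsistent vector, $f_{i-1}$ is constant, of absolute value at most $2$. So Proposition 3.2.2 applies to $f_{i-1}(1-\xi_i/M)$ with $L=4$. It gives
$$[f_i]\equiv_{c'}[f_{i-1}]-\tfrac1M[f_{i-1}]\otimes[\xi_i],\qquad c'=32kp^2eW .$$
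Average over $\phi_i$. By the hypothesis and (6), the last term becomes $\equiv_{2Wc}0$. Summing over $i$, we get
$$q_0=[f_0]\equiv_{t(c'+2Wc)}\mathbb E[f_t].$$
Since $W\le(pe+1)^{2k}$, we can choose $t=(kne)^{O(1)}$ so that $\|f_t\|\le\frac14$ by (6). Then $|\operatorname{sg}[f_t]|\le\frac14$ and $W=(kne)^{O(k)}$. ∎

## 4. Hermite's theory

Let $w$ be a regular element of an algebra. At any ordering of $K$, the signature of $\langle1\rangle+\langle w\rangle$ is twice the number of real points where $w>0$. We express the nonnegativity of this number by an identity with tensor squares.

Put $\Theta=(2^kd)^k$. A quantity is *small* if it is at most $\Theta^{O(1)}$. From now on, $\equiv$ means $\equiv_c$ with $c=\Theta^{O(k)}$.

**Theorem 4.1 (Hermite's theory as a sum of tensor squares).** *Let $A$ be an algebra of small rank $r\ge2$ whose basis elements have small height. Let $w\in A$ be regular, of small height. There is a random diagonal form $\phi$, of small size and with entries of small degree, such that*
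$$2\big(\langle1\rangle_A+\langle w\rangle_A\big)\equiv\mathbb E(\phi\otimes\phi).$$

*Proof.* *Reduction to one variable.* Let $\theta$ be a general rational linear combination of the basis, and let $\Pi\in B[T]$ be its characteristic polynomial. The values of $\theta$ at the $r$ geometric points depend on the chosen coefficients through an invertible linear map. So we may assume that $g_i=\Pi^{(i)}(\theta)$ is regular for $1\le i<r$.

The subalgebra $E=B[\theta]\cong B[T]/(\Pi)$ is included in $A$ by a matrix of small degree. If $\Delta$ is the determinant of this matrix, then $\Delta^2w\in E$. By Lemma 3.1.2(1), we may replace $(A,w)$ by $(E,\Delta^2w)$.

Put
$$\Xi=\frac{\Pi(T')-\Pi(T)}{T'-T},\qquad E'=B[T,T']/(\Pi(T),\Xi).$$
The geometric points of $E'$ are the ordered pairs of distinct roots of $\Pi$. The map $(\alpha,\beta)\mapsto\Xi\alpha+(T'-T)\beta$ embeds $E\oplus E'$ in $E\otimes E$. It multiplies by $\Pi'(T)$ on the diagonal and by $T'-T$ off the diagonal. By Lemma 3.1.2(1), for regular $a,b\in E$,
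$$\langle a\rangle_E\otimes\langle b\rangle_E\equiv\langle ab\rangle_E+\langle a(T)b(T')\rangle_{E'}. \tag{7}$$

*Thom's lemma.* In $E'$, consider the list consisting of $r$ copies of $T'-T$ and of the elements $g_i(T)$, $g_i(T')$ for $1\le i<r$. We claim that no consistent vector gives the same sign $\eta_i$ to $g_i(T)$ and $g_i(T')$ for every $i$.

We use the mixed Taylor formulas [LPR, Section 6.1]. For every $\varepsilon\in\{\pm1\}^r$ there are positive rationals $c_i$ and elements $T_i\in\{T,T'\}$ such that
$$\varepsilon_1\big(\Pi(T')-\Pi(T)\big)=\sum_{i=1}^r\varepsilon_ic_i\,\Pi^{(i)}(T_i)\,(T'-T)^i .$$
These identities follow from $\Pi(T')-\Pi(T)=\int_T^{T'}\Pi'$ by repeated integration by parts, choosing each primitive to vanish at the appropriate endpoint.

Suppose that such a consistent vector exists, with functional $\lambda$. Let $\kappa$ be the sign of $T'-T$, put $\eta_r=1$, and take $\varepsilon_i=\eta_i\kappa^i$. Then $\lambda$ is positive on every term on the right, while the left side is zero in $E'$. This proves the claim.

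Let $f$ be the indicator function of the condition that $g_i(T)$ and $g_i(T')$ have equal signs for every $i$. It has norm $1$ and vanishes on $\mathcal S$. Let $I$ be a uniformly random subset of $\{1,\dots,r-1\}$. For every regular $b\in E'$, Proposition 3.2.2 gives
$$\mathbb E\,\langle b\,g_I(T)g_I(T')\rangle_{E'}=[f]_b\equiv0. \tag{8}$$

*Conclusion.* Put $\phi_I=\langle g_I\rangle_E\perp\langle wg_I\rangle_E$, and expand $\phi_I\otimes\phi_I$ by (7). By Lemma 3.1.2(1), the four terms on $E$ add up to a virtual form $\equiv2\langle1\rangle_E+2\langle w\rangle_E$. The four terms on $E'$ have expectation $\equiv0$ by (8). Finally, diagonalize each $\phi_I$ by Lemma 3.1.2(2). ∎

## 5. Elimination of the variables

We construct a chain of complete intersections without real points, each cut out in the previous one by a perturbed Jacobian. The only result used later is Theorem 5.3.1.

### 5.1 The Euler–Jacobi formula

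Let $h_1,\dots,h_j\in B[y_1,\dots,y_j]$ have total degrees at most $d_1,\dots,d_j$ in $(x,y)$, with all $d_i\geq1$. We call this system *admissible* if:

- the homogeneous parts of degrees $d_i$ of the $h_i$, evaluated at $x=0$, have no common nontrivial zero over $\overline{\mathbf F}$;
- the zeros of the system over $\overline K$ are simple.

Put $\rho=\sum(d_i-1)$, and let $J$ be the Jacobian determinant with respect to $y$. We recall two standard facts; see [GH, Chapter 5] for Macaulay's theorem and the Euler–Jacobi formula.

First, the quotient $A$ is free over $B$ of rank $\prod d_i$, with a basis of monomials $e_a$ in $y$ of degrees $|a|\le\rho$. There are as many basis elements of degree $i$ as of degree $\rho-i$, and exactly one has degree $\rho$. If a polynomial has total degree at most $n$, its coordinate on $e_a$ has degree at most $n-|a|$. To see this, lift a monomial basis of the graded quotient by the leading parts and reduce by induction on the degree in $y$.

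Second, the Euler–Jacobi formula states that $\operatorname{Tr}(e_a/J)=0$ when $|a|<\rho$.

**Lemma 5.1.1.** *The matrix $R=(\operatorname{Tr}(e_ae_b/J))_{a,b}$ is a form, and $R\equiv_0\sigma\langle1\rangle$. Here $\sigma$ is the signature of $R$ at any ordering of $K$ extending that of $\mathbf F$.*

*Proof.* Let $e_*$ be the basis element of degree $\rho$. The coordinate of $J$ on $e_*$ is a constant, and $\operatorname{Tr}(J/J)\neq0$. So $\operatorname{Tr}(e_*/J)$ is a nonzero constant. Therefore $R_{ab}$ lies in $B$, vanishes if $|a|+|b|<\rho$, and is constant if $|a|+|b|=\rho$. The matrix $R$ is nonsingular because $A\otimes K$ is étale.

The $e_a$ with $|a|<\rho/2$ span a totally isotropic subspace. Its orthogonal is spanned by the $e_a$ with $|a|\le\rho/2$, and the induced form $R_0$ on the quotient is constant. Hence $R_0$ has signature $\sigma$. The same reduction, applied to the nondegenerate form $\ell_D[gR]$, shows that its signature is $\sigma$ times that of $\ell_D[g]$. ∎

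### 5.2 A chain of Jacobians

We define polynomials $f_j\in\mathbf F_j[y_1,\dots,y_k]$ for $1\le j\le k$. Let $J_j$ be the Jacobian determinant of $f_1,\dots,f_j$ with respect to $y_1,\dots,y_j$. Let $A_j$ be the quotient of $B[y_1,\dots,y_j]$ by the polynomials
$$f_i(y_1,\dots,y_j,x_{j+1},\dots,x_k),\qquad 1\le i\le j. \tag{9}$$
Put $A_0=B$ and $J_0=1$. Start with
$$f_1=P(y)+\delta_1\Big(1+\sum_iy_i^d\Big),\qquad d_1=d .$$
This polynomial is positive on every real closed extension of $\mathbf F$, and (9) is admissible for $j=1$.

Suppose that (9) is admissible for some $j<k$, and put $d_{j+1}=\sum_{i\le j}(d_i-1)$. We take
$$f_{j+1}=J_j+\delta_{j+1}u_{j+1},$$
where $u_{j+1}$ is a general polynomial of degree $d_{j+1}$ with rational coefficients.

Then (9) is admissible for $j+1$. Indeed, admissibility is a Zariski open condition on $f_{j+1}$, defined over $\mathbf F_j$ and invariant under scaling. It is also nonempty. The curve $f_1=\dots=f_j=0$ in the variables $y_1,\dots,y_{j+1}$ is generically reduced and has finitely many points at infinity. A general leading form avoids these points, and a general constant term makes the intersection transversal. So the condition holds for $u_{j+1}$, and hence for $u_{j+1}+\delta_{j+1}^{-1}J_j$, since $\delta_{j+1}$ is transcendental over $\mathbf F_j$.

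We have $d_j\le2^kd$, so $A_j$ has rank at most $\Theta$. Its basis elements have small height. Because $f_1>0$, for $j\geq1$ every form $\langle a\rangle_{A_j}$ has signature zero at every ordering of $K$ extending that of $\mathbf F$.

Put $q_j=\langle1\rangle_{A_j}$ for $j\ge1$, and recall that $q_0=\langle1\rangle-\langle P\rangle$.

**Proposition 5.2.1 (Elimination of one variable).** *For $0\le j<k$ there is a regular element $w\in A_{j+1}$, of small height, with $\langle w\rangle_{A_{j+1}}\equiv-q_j$.*

*Proof.* In the variables $y_1,\dots,y_{j+1}$, with $y_i=x_i$ for $i>j+1$, consider the system
$$f_1,\ \dots,\ f_j,\ (y_{j+1}-x_{j+1})f_{j+1}.$$
Its zeros are those of $A_{j+1}$, together with those of $A_j$ extended by $y_{j+1}=x_{j+1}$. These two sets are disjoint, because the zeros of $A_{j+1}$ are algebraic over $\mathbf F(x_{j+2},\dots,x_k)$. The Jacobian of the system equals $w'=(y_{j+1}-x_{j+1})J_{j+1}$ on the first set and $J_jf_{j+1}$ on the second. The system is therefore admissible.

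Let $R$ be its form from Lemma 5.1.1. Pull $R$ back along the map $(\alpha,\beta)\mapsto w'\alpha+J_jf_{j+1}\beta$, where $\alpha$ and $\beta$ run over the monomial bases of $A_{j+1}$ and $A_j$. This map has a matrix of small degree, and the result is $\langle w'\rangle_{A_{j+1}}\perp\langle J_jf_{j+1}\rangle_{A_j}$. Hence
$$\langle w'\rangle_{A_{j+1}}+\langle J_jf_{j+1}\rangle_{A_j}\equiv\sigma\langle1\rangle,$$
with $\sigma=1$ if $j=0$ and $\sigma=0$ otherwise.

If $j=0$, Lemma 3.1.2(3) gives $\langle f_1\rangle\equiv_0\langle P\rangle$, and we take $w=-w'$. If $j\ge1$, it gives $\langle J_jf_{j+1}\rangle_{A_j}\equiv_0\langle J_j^2\rangle_{A_j}\equiv q_j$, and we take $w=w'$. ∎

### 5.3 Nonnegative polynomials are balanced

**Theorem 5.3.1.** *A nonnegative polynomial of degree $d\ge2$ in $k$ variables is $D$-balanced for every $D\ge(2^kd)^{Ck^2}$.*

*Proof.* By Proposition 5.2.1 and Theorem 4.1, there are random diagonal forms $\phi_1,\dots,\phi_k$, of small size and degree, with
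$$2(q_j-q_{j-1})\equiv\mathbb E(\phi_j\otimes\phi_j)\qquad(1\le j\le k).$$
The matrix $q_k$ is constant with signature zero, so $q_k\equiv_00$. Add the $k$ relations, and put $\phi=\phi_j$ with $j$ uniformly random. We get $2q_0+k\,\mathbb E(\phi\otimes\phi)\equiv0$.

By Theorem 3.3.1, $|\operatorname{sg}(q_0)|\le\frac14+\Theta^{O(k)}/D$. This is at most $\frac12$ when $C$ is large enough. For generic $\ell$ we conclude that
$$n_+(\ell_D[1])+n_-(\ell_D[P])=N_D\big(1+\tfrac12\operatorname{sg}(q_0)\big)\le\tfrac54N_D .$$
The restrictions of generic functionals are dense in the dual of $V_{2D+d}$, and both indices are lower semicontinuous. So the inequality holds for every $\ell$. ∎

## 6. Moving the denominators

We show that the denominator can be moved away from any finite set of complex points where $P\neq0$. The only result used later is Theorem 6.2.

**Proposition 6.1.** *Let $n=2^k$. Let $P$ have degree $d\ge2$, and suppose that $Q^2P$ is a sum of $n$ squares, where $Q\ne0$ and all polynomials have degree at most $e$. Let $X\subset\mathbb C^k$ be a finite set on which $P$ does not vanish. Then there are two identities*
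$$Q_a^2P=\sum_{i=1}^nP_{a,i}^2\qquad(a=1,2),$$
*with real polynomials of degree $(nd)^{O(1)}e$, such that $Q_1$ and $Q_2$ have no common zero in $X$.*

*Proof.* Lemma 2.2.1 gives a matrix $M$ and a polynomial $G\neq0$, of degree at most $3^ke$, with $M^{\mathrm t}M=G^2P\,I_n$. Let $\mathcal O$ be the ring of real rational functions that are regular on $X$. Choose $\xi\in\mathbb R^k$ at which the leading form of $G$ is nonzero. Write $p(t)$, $g(t)$, $M(t)$ for $P$, $G$, $M$ evaluated at $x+t\xi$.

Choose distinct negative numbers $\tau_1,\dots,\tau_d$ such that every $p(\tau_i)g(\tau_i)$ is a unit of $\mathcal O$. Put
$$\nu_0=t\prod_i(t-\tau_i),\qquad\nu_1=\nu_0+c\,p .$$
At each point of $X$, the polynomials $\nu_0$ and $p$ are coprime. So for a general real $c$, both $p$ and $g$ are units of $\mathcal O[t]/(\nu_1)$.

For a monic polynomial $\nu$ of degree $d+1$, let $\beta_\nu(u)$ be the coefficient of $t^d$ in the remainder of $u$ modulo $\nu$. The matrix of $\beta_\nu(puu')$ in the Horner basis of $\nu$ is the Bezoutian matrix, whose entries are the coefficients of
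$$\frac{\nu(t)p(t')-\nu(t')p(t)}{t-t'}.$$
This matrix is the same for $\nu_0$ and $\nu_1$. We compute the orthogonal sum of $n$ copies of it in two ways. Let $H$ be the diagonal matrix with $nd/2$ entries $1$ and $nd/2$ entries $-1$.

For $\nu_0$, the form is diagonal in the Lagrange basis, with entries $p(\tau)/\nu_0'(\tau)$ at the roots $\tau$ of $\nu_0$. The signs of $\nu_0'(\tau)$ alternate, starting with $+$ at $\tau=0$. Using the matrices $M(\tau_i)/g(\tau_i)$, we see that $n$ copies are isometric over $\mathcal O$ to $PI_n\perp H$.

For $\nu_1$, the matrix $M(t)/g(t)$ gives an isometry from $n$ copies of $\beta_{\nu_1}(puu')$ to $n$ copies of $\beta_{\nu_1}(uu')$. In the monomial basis, the latter form is $S_0S$, where $S_0$ is the antidiagonal matrix of ones and $S$ is a unipotent triangular Toeplitz matrix. The binomial series for $S^{1/2}$ is finite and gives a congruence with $S_0$. So $n$ copies are isometric over $\mathcal O$ to $I_n\perp H$.

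We thus have a block matrix $U=(U_{ij})_{1\le i,j\le2}$ over $\mathcal O$ with
$$U^{\mathrm t}(I_n\perp H)U=PI_n\perp H .$$
By Cramer's rule, its entries have a common denominator that does not vanish on $X$, and all degrees are $(nd)^{O(1)}e$.

It remains to cancel $H$. Let $\Lambda$ be a real isometry of $H$ with $\det(\Lambda-U_{22})\ne0$. Let $v$ be the first basis vector of $\mathbb R^n$, and put $w=(\Lambda-U_{22})^{-1}U_{21}v$. Then $U(v,w)=(U_{11}v+U_{12}w,\ \Lambda w)$, so
$$|U_{11}v+U_{12}w|^2=P .$$
This representation is regular at every point of $X$ where $\det(\Lambda-U_{22})$ is nonzero.

At any given point of $X$, some diagonal $\Lambda$ with entries $\pm1$ has this property, because the determinant is a nonzero multiaffine polynomial in the diagonal entries. The orthogonal group of $H$ has two irreducible components, and the real points are Zariski dense in each. A general $\Lambda$ in each component gives the two identities. ∎

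**Theorem 6.2 (Denominators without superfluous zeros).** *Let $P\in\mathbb R[x]$ be nonnegative, of degree $d\ge2$. There are $2k+2$ identities $Q_a^2P=\sum_{i=1}^{2^k}P_{a,i}^2$, of degree $(2^kd)^{O(k^2)}$, such that $P$ vanishes at every common complex zero of the $Q_a$.*

*Proof.* Theorems 5.3.1 and 2.2.2 provide one identity. Apply Proposition 6.1 to this same identity $k+1$ times. At each stage, consider the common zeros in $\{P\ne0\}$ of the $Q_a$ found so far, and let $X$ contain a point of each irreducible component. The dimension of this set drops at every stage. ∎

## 7. Proof of the main theorems

*Proof of Theorem 1.4.1.* Combine Theorems 5.3.1 and 2.2.2. ∎

*Proof of Theorem 1.4.2.* The case of a constant $P$ is trivial. Otherwise $2\le d\le2e$. Combine Proposition 2.1.2 and Theorem 2.2.2 with $D=9ke$. ∎

*Proof of Theorem 1.4.3.* With the notation of Theorem 6.2, put $Q=\sum_aQ_a^2$. Its real zeros are zeros of $P$. Moreover, $Q^2P=Q\sum_{a,i}P_{a,i}^2$ is a sum of $(2k+2)^22^k$ squares. ∎

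*Proof of Theorem 1.4.4.* We may assume $h\neq0$. Introduce variables $z_0,\dots,z_m$ and put
$$f=\sum_if_i^2+\sum_j(z_j^2-g_j)^2+(z_0h-1)^2 .$$
This polynomial in $n$ variables has no real zero.

By quantifier elimination for one block of quantifiers [BPR, Theorem 14.16], the graph of $R\mapsto\min_{|x|^2+|z|^2\le R}f$ lies on a plane curve of degree $d^{O(n)}$. So this minimum is at least a constant times $R^{-E}$ for large $R$, with $1\le E\le d^{O(n)}$. For a large constant $c$, the polynomial
$$G=c\,(1+|x|^2+|z|^2)^Ef-1$$
is therefore positive.

Apply Theorem 6.2 to $G$. It gives $2n+2$ polynomials $Q_a$ of degree $d^{O(n^3)}$. Put $Q=\sum Q_a^2$. Then $\sigma=QG$ is a sum of $(2n+2)2^n$ squares.

The effective Nullstellensatz [Ko] states that if a polynomial $G$ vanishes at the common complex zeros of the $Q_a$, and all degrees are at most $D\geq2$, then $G^u=\sum b_aQ_a$ with $u$ and $\deg b_a$ at most $D^{O(n)}$. Here these bounds are $d^{O(n^4)}$, and the $b_a$ may be taken real.

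Put $b=\sum b_a^2$. Lagrange's identity gives $bQ=G^{2u}+\sigma'$, where $\sigma'$ is a sum of $\binom{2n+2}2$ squares. Hence
$$1+\sigma'+b\sigma=(1+G)\Big(bQ-\frac{G^{2u}-1}{G+1}\Big).$$
The right side is a multiple of $f$. The polynomial $\sigma'+b\sigma$ is a sum of at most $5(n+1)^22^n$ squares.

Reduce this identity modulo the $z_j^2-g_j$, and keep the part that does not involve $z_1,\dots,z_m$. A square $\big(\sum_Ja_Jz_J\big)^2$, with $a_J\in\mathbb R[x,z_0]$, becomes $\sum_Jg_Ja_J^2$. Finally, substitute $z_0=1/h$ and multiply by an even power of $h$ to clear denominators. The result is an identity (2) of degree $d^{O(n^4)}$ with the stated number of squares. ∎
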